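\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{qthm}{Theorem}
\renewcommand{\theqthm}{\Alph{qthm}}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bds}{\mathcal{K}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Mixing billiards in random convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the billiard in a random convex body of $\mathbb{R}^{d+1}$, obtained from any smooth body of positive curvature by an arbitrarily small $\mathcal{C}^2$ perturbation. If $d\geq3000$ then, almost surely, the billiard map is mixing, the correlations of smooth observables are $O(n^{-d/2000})$, and the central limit theorem holds. In high dimension, tables with these properties are therefore dense among all convex bodies of class $\mathcal{C}^2$. Baire categories give the opposite answer: in every dimension, any prescribed rate of mixing fails for most convex bodies.
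\end{abstract}
\maketitle

\section{Introduction and results}

Throughout, $\E=\mathbb{R}^{d+1}$, and $\bds$ is the Baire space of convex bodies of $\E$, with the Pompeiu--Hausdorff metric. If $K\in\bds$ has a $\mathcal{C}^1$ boundary, its \emph{billiard map} $T$ sends an oriented chord crossing the interior of $K$ to the chord obtained by reflection at its end. Double normals are the points of period two of $T$. We identify a chord with its oriented line. The motion-invariant measure on lines then gives a finite $T$-invariant measure $\mu$; let $\bar\mu$ be its normalization. For functions $f,g$ on $\E^2$, regarded as functions of the two ends of a chord, put
\[
\Cov_n(f,g)=\int f\cdot(g\circ T^n)\,d\bar\mu-\int f\,d\bar\mu\int g\,d\bar\mu .
\]
The billiard is \emph{mixing} if $\Cov_n(f,g)\to0$ for all $f,g\in L^2(\mu)$. We write $\|f\|$ for the $\mathcal{C}^{2d+3}$ norm on $\E^2$, and call $f$ an \emph{observable} if this norm is finite.

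Can a smooth convex table be mixing? In the plane, too much smoothness rules it out.

\begin{qthm}[\cite{Laz}]
A planar convex billiard with positive curvature and sufficiently many derivatives is not ergodic.
\end{qthm}

At the other end of the scale are the typical bodies.

\begin{qthm}[\cite{Klee}, \cite{Gru77}]\label{KG}
Most convex bodies are strictly convex and have a $\mathcal{C}^1$ boundary.
\end{qthm}

P. Gruber \cite{Gru90} investigated their billiards. A. Rivi\`ere, J. Rouyer, C. V\^{\i}lcu and T. Zamfirescu \cite{RRVZ} showed that already the trajectories of period two form a Cantor set. Their work is our starting point; we ask instead what almost all trajectories do. Typical planar $\mathcal{C}^1$ tables are weakly mixing, see \cite{Tro}. In any dimension, a $\mathcal{C}^2$-open and dense set of smooth convex tables has positive topological entropy \cite{BDLGT}, but this gives no information on $\mu$.

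The convex tables known to have strong statistical properties have corners or jumps of curvature. They include the stadium of L. Bunimovich \cite{Bun}, whose correlations decay polynomially \cite{Mar}, and the three-dimensional tables of \cite{BD}. Recently, W. Fan and B. Hasselblatt \cite{FH} proved the ergodicity of some strictly convex planar tables with two corners. How smooth a chaotic convex table can be is the subject of \cite{BG}. To our knowledge, no convex table of class $\mathcal{C}^2$ was known to be mixing, in any dimension.

\medskip
Our results are as follows. To any $\mathcal{C}^\infty$ convex body $K_0$ of positive curvature we attach a random convex body $K_\omega$. It is of class $\mathcal{C}^2$, has positive curvature, and is as $\mathcal{C}^2$-close to $K_0$ as we wish. Only the table is random: once it is chosen, the reflections are exact.

If $d\geq3000$ then, almost surely, the billiard in $K_\omega$ is mixing, and
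\[
|\Cov_n(f,g)|\leq C_\omega\,n^{-d/2000}\,\|f\|\,\|g\|
\]
for all observables. Moreover, every real observable satisfies the central limit theorem (Theorems \ref{decay}--\ref{clt} in Section \ref{s:decay}). In particular, tables with these properties are dense in the $\mathcal{C}^2$ topology, and some are arbitrarily close to a ball.

Such tables cannot be found by a category argument in $\bds$. Using double normals, we show that the bodies obeying any given rate of mixing form a meagre set (Theorem \ref{most} in Section \ref{s:most}).

The main step is to prove that, for a long time, most trajectories do not come back very close to a previous point of reflection (Theorem \ref{loops} in Section \ref{s:long}). Until such a return, the fine structure of the boundary acts as independent noise. This principle is classical for motion in random media \cite{KP}; see also \cite{EGH}. Here the unperturbed dynamics is arbitrary, and grazing trajectories cannot be discarded. The selection of closest returns in Section \ref{s:short} is in the spirit of \cite{Pugh} and \cite{KH}. Section \ref{s:graz} exploits the instability of grazing motion on $\mathcal{C}^2$ tables, a phenomenon discovered by B. Halpern \cite{Hal}.

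\section{Preliminaries}\label{s:pre}

Until Section \ref{s:most} we assume $d\geq3000$. Put the origin inside $K_0$, and let $G_0+1$ be the square of the gauge of $K_0$. Fix a large integer $j_0$, and a smooth function $\psi$ with compact support in the open ball $B(0,\frac12)$, equal to $1$ on $B(0,\frac14)$.

An integer $j\geq j_0$ is a \emph{level} unless $8^i-i^2<j<8^i$ for some integer $i$. If $j$ is a level, $\rho=2^{-j}$ is a \emph{scale}. The \emph{cells} of scale $\rho$ are the balls $B(o,\rho/2)$, where $o$ belongs to $\frac{\rho}{8\sqrt{d+1}}\mathbb{Z}^{d+1}$ and lies within $2^{-j_0}$ of $\partial K_0$. The \emph{core} of such a cell is $B(o,\rho/4)$.

To each cell $c$ of level $j$ we attach $\eta_c=j^{-6}$ and two random parameters: $a_c\in\E$, with density proportional to $(1-|a|^2)_+^2$, and $b_c\in[-j^3,j^3]$, with density proportional to $1/\cosh b$. All parameters are independent, and $\omega$ denotes their family. Define
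\[
G(x)=G_0(x)+\sum_c\eta_c\rho_c^2\,\psi(\xi_c)\bigl(b_c+\ip{a_c}{\xi_c}\bigr),
\qquad \xi_c=\frac{x-o_c}{\rho_c},
\]
and $K_\omega=\{G\leq0\}$.

Level $j$ contributes $O(j^{-3})$ to the $\mathcal{C}^2$ norm of the sum. Hence, for large $j_0$ and every $\omega$, the Hessian of $G$ lies between two fixed positive multiples of the identity away from the origin. Thus $K_\omega$ is a $\mathcal{C}^2$ convex body of positive curvature, and tends to $K_0$ in the $\mathcal{C}^2$ topology as $j_0\to\infty$, uniformly in $\omega$. Each point of $\partial K_\omega$ lies in a core of every scale.

By convexity, a line of direction $v$ leaves $K_\omega$ at its point $x$ if and only if $G(x)=0$ and $\ip{\nabla G(x)}{v}>0$. So, whether a given sequence of points is a trajectory depends only on the parameters of the cells containing those points. We refer to this fact as \emph{locality}.

All estimates depend on a large integer $i$. With $i'=\lfloor i/2\rfloor$ and $k'=8^{i'}$, put
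\begin{gather*}
k=8^i,\qquad r=2^{-k},\qquad \delta=r^4,\qquad L=2^{\sqrt k},\qquad m=k^{15},\\
D=2^{i'^2/2},\qquad \lambda=2^{-k'}D,\qquad W=2^{5i^2},\qquad N=W^4 .
\end{gather*}
As $i\to\infty$, $D$ and $W$ exceed every power of $k$, while $W=L^{o(1)}$ and $L^{-1}\leq\lambda\leq L^{-1/4}$. All integers in $[k,7k]$ are levels. There is no scale strictly between $\lambda/D$ and $\lambda D$. Consecutive scales in $[2^{-k^2},\lambda]$ have ratio at most $2^{4i^2}$.

Constants denoted by $C$, or implied by $O$ and $\asymp$, do not depend on $i$ or $\omega$. A quantity is \emph{negligible} if it is $O(r^A)$ for every $A$. We call $\omega$ \emph{regular} if $|b_c|\leq j^3-1$ for every cell of level $j\geq k'$. The opposite event has probability at most $\sum_{j\geq k'}2^{Cj}e^{-j^3}$, which is negligible.

A \emph{path} consists of an oriented line and points $x_0,\dots,x_n$; we put $\ell_s=|x_s-x_{s-1}|$. The \emph{trajectory} of a line is the path formed by its exit point $x_0$ and the subsequent points of reflection. Choosing $\omega$ at random, and then the line according to $\mu$, we get a finite measure $\PP$. The sequence $(x_s)$ is stationary and reversible under $\PP$. Two independent lines in the same body give a measure $\PP_2$ on pairs of trajectories. Expectation over $\omega$ is denoted by $\EE$.

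At an end of a chord, let $v$ be its unit direction and $\nu$ the outer unit normal. We write $\sigma=|\ip v\nu|$ and $p=v-\ip v\nu\nu$. Reflection preserves $\sigma$ and $p$. If $dA$ is the area element of $\partial K_\omega$ then, for chords $xx'$ of length $\ell$,
\[
d\mu=dA(x)\,dp=\sigma\sigma'\ell^{-d}\,dA(x)\,dA(x').
\]
A chord is \emph{long} if $\ell\geq\lambda$. The distance between two chords is the larger of the distances between their corresponding ends.

\begin{lem}\label{geo}
The following hold for every $\omega$.

\emph{(a)} At both ends of a chord, $\sigma\asymp\ell$. Consecutive chords have comparable lengths, and their directions differ by $O(\ell)$. The density of $\mu$ with respect to $dA\,dA$ is at least $1/C$.

\emph{(b)} On chords of length at least $\lambda/C$, that density is at most $L^C$, and $T^{\pm1}$ are $L^C$-Lipschitz.

\emph{(c)} Between a chord shorter than $\lambda$ and a chord longer than $k\lambda$, a trajectory has at least $m+4$ consecutive long chords.

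\emph{(d)} Let $yy'$ be a long chord of length $\ell$, and $xx'$ a chord with $|x'-y'|\leq|x-y|=\Delta\leq r$. Let $p$, $p^y$ be their tangential components at $x$, $y$, and write $p^y=|p^y|e$ with $e$ a unit tangent vector at $y$. Then $|\ip{p-p^y}{e}|\leq C\ell\Delta$.
\end{lem}

\begin{proof}
Let $\varphi$ be the restriction of $G$ to the chord, parametrized by $[0,\ell]$. Since $\varphi''\asymp1$ and $|\nabla G|\asymp1$ on the boundary, we get (a). Part (b) follows, because the curvature is bounded and the angles of incidence are at least $\lambda/C$.

For (c), let $\lambda\leq\ell\leq k\lambda$. We have
\[
\varphi'(0)+\varphi'(\ell)=\frac1\ell\int_0^\ell\bigl(\varphi'(0)+\varphi'(\ell)-2\varphi'(t)\bigr)dt .
\]
The right-hand side is linear in $\varphi$ and vanishes on quadratic polynomials. The sum of $G_0$ and the terms of scale at least $\lambda D$ has third derivatives $O(1/(\lambda D))$ near the boundary. The sum of the other terms has gradient $O(\lambda/D)$. Therefore $|\sigma'-\sigma|\leq C(\ell^2/\lambda+\lambda)/D\leq Ck\sigma/D$. Changing $\sigma$ by a factor $2$ in this range takes at least $D/(Ck)>m+4$ chords.

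For (d), the identity
\[
\ip{x-x'}{\nu}-\ip{y-y'}{\nu^y}=\ip{x-y}{\nu}-\ip{x'-y'}{\nu}+\ip{y-y'}{\nu-\nu^y}
\]
has three terms $O(\ell\Delta)$ on the right. Hence $\sigma-\sigma^y=O(\Delta)$ and $|p|^2-|p^y|^2=O(\ell\Delta)$. Also $|p-p^y|=O(\Delta/\ell)$. This last bound suffices if $|p^y|\leq\frac12$, since then $\ell\asymp1$. Otherwise, use $\Delta\leq\ell^3$ and
\[
2|p^y|\ip{p-p^y}{e}=|p|^2-|p^y|^2-|p-p^y|^2 .\qedhere
\]
\end{proof}

\section{Resampling}\label{s:res}

In this section we show that a cell visited only once can be treated as independent noise.

Suppose that a line of direction $v$ leaves $K_\omega$ at a point $x$ in the core of a cell $c$. Assume that the scale $\rho$ of $c$ is at most $\min(\ell,\lambda)$, where $\ell$ is the length of the chord. Write $\eta=\eta_c$, and for $|a|\leq1$ put
\[
\gamma(a)=\nabla G(x)+\eta\rho(a-a_c),\qquad b(a)=b_c+\ip{a_c-a}{\xi_c}.
\]
Replacing $(a_c,b_c)$ by $(a,b(a))$ keeps $x$ on the boundary and turns the normal into $\nu(a)=\gamma(a)/|\gamma(a)|$. Note that $\ip{\gamma(a)}{v}\asymp\ell$. Let $\pi$ be the probability density proportional to
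\[
\ip{\gamma(a)}{v}\,(1-|a|^2)_+^2\,\chi(b(a)),
\]
where $\chi$ is the density of $b_c$. The \emph{resampled normal} is $\nu(a)$, with $a$ drawn from $\pi$. For regular $\omega$,
\begin{equation}\label{pi}
\pi(a)=(1-|a|^2)^2_+\,H(a),\qquad H\asymp1,\quad|\nabla H|\leq C .
\end{equation}

\begin{lem}\label{cond}
Fix the line and the parameters of all cells other than $c$. Given the exit point $x$, the density $\pi$ does not depend on $(a_c,b_c)$, and it is the conditional density of $a_c$.
\end{lem}

\begin{proof}
Parametrize the line by arc length $t$. The equation $G(x)=0$ determines $b_c$ as a function of $(t,a_c)$, with $|\partial b_c/\partial t|=\ip{\nabla G(x)}{v}/(\eta\rho^2)$. Changing variables from $(b_c,a_c)$ to $(t,a_c)$ gives the result.
\end{proof}

We shall generate paths in $K_\omega$ according to \emph{rules}. At each step $1\leq s<n$, a rule may \emph{select} a cell of scale at most $\min(\ell_s,\lambda)$ whose core contains $x_s$. Its decisions depend only on the path up to $x_s$ and, when we work with $\PP_2$, on the whole second trajectory $y_0,\dots,y_n$. That second trajectory is never modified.

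At a selected step, the rule may also prescribe a \emph{push}, that is, a vector $w\perp\nu$ given as a function of the normal $\nu$. A fair coin is then tossed. On heads, the path leaves $x_s$ with tangential component $p+w$ instead of $p$. The push has \emph{size} $\kappa$ if $a\mapsto w(\nu(a))$ has $\mathcal{C}^1$ norm at most $\kappa\eta\rho\ell_s$. We always have $\kappa=o(1)$, so the outgoing ray enters $K_\omega$.

A path is \emph{private} if no cell selected at a step $s$ contains a point of either path other than $x_s$.

\begin{lem}\label{swap}
For any rule, the measure of a set of private paths is the same whether the true normals or the resampled normals are used at the selected steps.
\end{lem}

\begin{proof}
We may restrict attention to paths with a given list of selected steps and cells $c_s$; these cells are distinct. Fix the initial lines, the coins, and the parameters of all unlisted cells. Consider the modified procedure which, at step $s$, omits from $G$ all listed cells other than $c_s$. It omits all of them at unselected steps and along $y$. By locality, it produces a given private path with this list exactly when the original procedure does, for either kind of normals.

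In the modified procedure, the parameters of $c_s$ are independent of the past at step $s$. By Lemma \ref{cond}, the joint conditional law of $x_s$ and of the normal used there is the same for both kinds of normals. Induction on $s$ ends the proof.
\end{proof}

Let $r^7\leq\rho\leq\lambda$. To \emph{resample $x_s$ at scale $\rho$} means to select, provided that the incoming chord is long, a cell of the largest scale not exceeding $\rho$, and to use the resampled normal. The cell is chosen as a function of $x_s$. Call $x_s$ \emph{$\rho$-isolated} if its distance to all other points under consideration is at least $\rho$. By Lemma \ref{swap}, in estimating an event on which certain points are $\rho$-isolated, we may resample them at scale $\rho$. Irregular $\omega$ contribute a negligible error, which we shall usually omit.

\begin{lem}\label{dens}
Let $\omega$ be regular, and let $x_s$ be resampled at scale $\rho$.

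\emph{(a)} Given the past, $x_{s+1}$ has density at most $L^C\rho^{-d}$ with respect to $dA$.

\emph{(b)} If $x_{s+1}$ is also resampled at scale $\rho$, the chord $x_{s+1}x_{s+2}$ has density at most $L^C\rho^{-2d}$ with respect to $\mu$. It lies within $L^C\rho$ of $T^2(x_{s-1}x_s)$.

\emph{(c)} For two long chords ending at $x_s$, whose tangential components differ by at most $L^{-C}\rho$, the laws of the outgoing lines have a common part of mass at least $L^{-C}$.
\end{lem}

\begin{proof}
By \eqref{pi}, the resampled normal lies within $C\rho$ of the true one, and has density at most $L^C\rho^{-d}$ on the sphere. Its density is at least $L^{-C}\rho^{-d}$ within distance $L^{-C}\rho$ of $\nu(0)$, a vector which does not depend on $v$. The reflection $\nu\mapsto v'=v-2\ip v\nu\nu$ has inverse $v'\mapsto(v-v')/|v-v'|$. On the relevant sets, both maps are $L^C$-Lipschitz, also in the variable $v$. The correspondence between $v'$ and $x_{s+1}$ is $L^C$-Lipschitz in both directions. Together with Lemma \ref{geo}(a),(b), this gives the three statements.
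\end{proof}

\begin{lem}\label{push}
Consider a rule with at most $n$ pushes, of size $\kappa$. Let $\PP^*$ be the measure obtained from it with true normals. For every set $X$ of private paths, up to a negligible term,
\[
\PP(X)\leq Ce^{Cn\kappa^2}\,\PP^*(X)^{1/2}.
\]
The same holds for $\PP_2$.
\end{lem}

\begin{proof}
By Lemma \ref{swap}, we may use resampled normals on both sides. Fix a regular $\omega$ and the initial lines. A pushed direction is $p+w-\tilde\sigma\nu$, where $\tilde\sigma^2=1-|p+w|^2$. It is the ordinary reflection of $v$ for a normal parallel to $\nu-w/(\sigma+\tilde\sigma)$. Thus the push amounts to replacing $a$ by
\[
a-\frac{|\gamma(a)|\,w}{\eta\rho(\sigma+\tilde\sigma)} .
\]
Here $\sigma,\tilde\sigma\asymp\ell_s$, and their derivatives in $a$ are $O(\ell_s)$. So this map is $C\kappa$-close to the identity in $\mathcal{C}^1$.

Let $\tilde\pi$ be the density of the resulting parameter, coin included, and let $u=(1-|a|^2)_+$. By \eqref{pi}, $\tilde\pi\geq\pi/2$ and $|\tilde\pi-\pi|\leq C\kappa(u+\kappa)$. Hence $(\tilde\pi-\pi)^2/\tilde\pi\leq C\kappa^2$ where $u\geq\kappa$. Where $u<\kappa$, this ratio is at most $\tilde\pi\leq C\kappa^2$. It follows that $\int\pi^2/\tilde\pi\leq1+C\kappa^2$, whatever the past.

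Consequently, the density of the unpushed law with respect to the pushed law has second moment at most $e^{Cn\kappa^2}$. The Cauchy--Schwarz inequality concludes.
\end{proof}

\section{Grazing trajectories}\label{s:graz}

A push of strength $\zeta$ has a cost quadratic in $\zeta$ in Lemma \ref{push}, but it can expand volume by an amount linear in $\zeta$. This is the mechanism behind the next lemma, and behind Lemma \ref{sep}.

\begin{lem}\label{graz}
The $\PP$-measure of the trajectories with $\ell_s\leq k\lambda$ for all $1\leq s\leq N$ is negligible.
\end{lem}

\begin{proof}
Since $\PP(\ell_s<2^{-k^2/2})\leq C2^{-k^2}$, we may assume that all $\ell_s\geq2^{-k^2/2}$. The direction of such a trajectory varies by at most $CNk\lambda=o(1)$. Hence
\begin{equation}\label{straight}
|x_t-x_s|\geq\tfrac12(\ell_{s+1}+\dots+\ell_t)\qquad(s<t).
\end{equation}
By Lemma \ref{geo}(a), $x_s$ is $\ell_s/C_0$-isolated for some constant $C_0$.

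At each step with $\ell_s$ in the above range, select a cell of the largest scale $\rho\leq\min(\ell_s/C_0,\lambda)$. Our trajectories are private, and $\eta\rho\geq\ell_s/W$. Prescribe the push $w=-\zeta\sigma^2p$, with $\zeta=W^{-3}$. It has size $CW^{-2}$.

The map $p\mapsto(1-\zeta(1-|p|^2))p$ is injective on the unit ball, and its Jacobian is at least $1+\zeta$ where $\sigma\leq Ck\lambda$. Fix $\omega$ and a sequence of coins with $h$ heads. Consider the initial lines whose pushed paths have all their lengths in the above range. They are mapped injectively into the space of chords, and $\mu$ is expanded by at least $(1+\zeta)^h$. So they have measure at most $C(1+\zeta)^{-h}$. The average of this bound over the coins is at most $Ce^{-N\zeta/4}=Ce^{-W/4}$. Since $N\kappa^2\leq C$, Lemma \ref{push} applies and gives a negligible bound.
\end{proof}

\section{Short loops}\label{s:short}

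Call a piece of trajectory \emph{good} if all its chords are long and its points are at mutual distances at least $r$.

\begin{lem}\label{short}
For $n\leq m+4$, the trajectories $x_0,\dots,x_n$ which have only long chords but are not good have $\PP$-measure at most $r^{d/3-o(1)}$.
\end{lem}

\begin{proof}
Each event below includes the requirement that the chords in the interval concerned be long. For an interval $I$ of indices, let $\mathrm{sep}(I)$ be the least distance between two of its points. Let $\rho(I)$ be the largest of $r,2r,4r,\dots$ not exceeding $\min(\lambda,\mathrm{sep}(I))$, and put $\rho(I)=r$ if there is none. There are at most $k$ possible values.

We first show, by induction on $n\leq100$, that
\begin{equation}\label{base}
\PP\bigl(\rho([0,n])=\rho\bigr)\leq L^C\rho^d .
\end{equation}
For $n=1$ this is clear, as $\rho>\lambda/2$. For $n>1$, fix the value $\rho'$ of $\rho([0,n-1])$. If $\rho'\leq4\rho$, the induction hypothesis suffices. Otherwise $x_{n-1}$ is $\rho'$-isolated, and $x_n$ is within $2\rho$ of an earlier point. Resampling $x_{n-1}$ gives the bound $L^C\rho'^d\cdot L^C(\rho/\rho')^d$, by Lemma \ref{dens}(a). This proves \eqref{base}.

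In general, let $I_0=[0,n]$. Let $I_{t+1}$ minimize $\rho(I)$ among the subintervals of $I_t$ of length $\lfloor\frac34|I_t|\rfloor$. Stop at the first $\tau$ with $|I_\tau|\leq100$; then $\tau\leq C\log k$. We fix the intervals and the values $\rho_t=\rho(I_t)$, where $\rho_0=r$. There are $k^{O(\log k)}=r^{-o(1)}$ choices.

For $t<\tau$, let $A_t$ be the event that $\rho(I_t)=\rho_t$ and that $\rho(I)\geq\rho_{t+1}$ for every subinterval $I\subset I_t$ of length $|I_{t+1}|$. Let $A_\tau$ be the event $\rho(I_\tau)=\rho_\tau$, and let $A_t$ be the sure event for $t>\tau$. Put $B_t=A_t\cap A_{t+3}\cap A_{t+6}\cap\cdots$. We claim that, up to a negligible term,
\begin{equation}\label{step}
\PP(B_t)\leq L^C(\rho_t/\rho_{t+1})^d\,\PP(B_{t+3})\qquad(t<\tau).
\end{equation}

We may assume that $\rho:=\rho_{t+1}>4\rho_t$. Relabel $I_t$ as $[0,n]$, so that $n>100$, and put $n'=\lfloor3n/4\rfloor$ and $s=n'-1$. The interval $I_{t+3}$, if defined, has length at most $27n/64$. After reversing time if necessary, it lies in $[0,s]$. Thus $B_{t+3}$ depends only on $x_0,\dots,x_s$.

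On $A_t$, points whose indices differ by at most $n'$ are at distance at least $\rho$. In particular, $x_s$ and $x_{s+1}$ are $\rho$-isolated. Moreover, some $x_u$ with $u\geq s+2$ is within $2\rho_t$ of one of $x_0,\dots,x_s$. Fix $u$ and distinguish two cases.

\textbf{Case 1.} The point $x_{u-1}$ is $\rho$-isolated in $x_0,\dots,x_u$. We stop the path at $u$ and resample $x_{u-1}$. Lemma \ref{dens}(a) gives \eqref{step}.

\textbf{Case 2.} Otherwise, $x_{u-1}$ is within $\rho$ of an earlier point, whose index must be less than $s$. Then the chord $x_{u-1}x_u$ lies in a set of measure at most $L^C\rho^d\rho_t^d$, determined by $x_0,\dots,x_s$. Resample $x_s$ and $x_{s+1}$. Since $x_{u-1}x_u=T^{u-s-2}(x_{s+1}x_{s+2})$ and $T$ preserves $\mu$, Lemma \ref{dens}(b) gives \eqref{step} again.

From \eqref{base} and \eqref{step} we get $\PP(B_0)\PP(B_1)\PP(B_2)\leq L^{C\log k}r^d=r^{d-o(1)}$. Our event is contained in each of $B_0$, $B_1$, $B_2$, and the lemma follows.
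\end{proof}

\section{Long loops}\label{s:long}

A \emph{loop} is a piece $x_t,\dots,x_u$ of a path which contains a long chord and satisfies $|x_t-x_u|<\delta$.

\begin{thm}\label{loops}
For $i$ large and $n\leq r^{-160}$, the trajectories $x_0,\dots,x_n$ containing a loop have $\PP$-measure at most $r^{d/4}$.
\end{thm}

We need two lemmas on pairs of trajectories. They say that neighbouring trajectories separate and seldom meet again. Put $\Delta_s=|x_s-y_s|$ and $\hat\Delta_s=\max(\Delta_{s-1},\Delta_s)$.

\begin{lem}\label{sep}
The pairs such that $y_0,\dots,y_m$ is good and $r^7\leq\hat\Delta_s\leq r/4$ for all $1\leq s\leq m$ have negligible $\PP_2$-measure.
\end{lem}

\begin{proof}
Let $X$ be the set of pairs of paths with these properties. As long as they hold, select at each step with $\Delta_s\geq r^7$ a cell of scale $\rho\in(\Delta_s/2,\Delta_s]$. Its level is in $[k,7k]$. On $X$ the point $x_s$ is $\Delta_s$-isolated, so the paths are private.

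Let $p^y$ and $e$ be as in Lemma \ref{geo}(d), at the point $y_s$; they are determined by the path $y$. Let $e_\nu$ be the projection of $e$ on $\nu^\perp$. Prescribe the push
\[
w=\zeta R\arctan(q/R)\,e_\nu,
\]
where $\zeta=k^{-13}$, $R=|y_s-y_{s-1}|\Delta_s$ and $q=\ip{p-p^y}{e}$.

Here $R\asymp\rho\ell_s$, and $q=\ip{v-p^y}{e}-\ip v\nu\ip\nu e$. For $\nu=\nu(a)$, the last two factors are $O(\ell_s)$ and have derivatives $O(\rho)$ in $a$. So $q/R$ has bounded derivatives, and the push has size $C\zeta/\eta\leq Ck^{-7}$.

Now fix $\omega$ and $y$, and use the true normals. For fixed $x_s$, the map $p\mapsto p+w$ is injective and does not decrease $|q|$. Its Jacobian is
\[
1+\frac{\zeta|e_\nu|^2}{1+q^2/R^2}\geq1 .
\]
Call a selected step \emph{effective} if $|q|\leq C_1R$ before the coin is tossed. Its Jacobian is then at least $1+\zeta/C$. Apply Lemma \ref{geo}(d) to the chord $x_{s-1}x_s$, at the end where $\Delta$ is larger. If $C_1$ is large enough, this shows that on $X$ one of any two consecutive steps is effective.

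The coins at the first $m/3$ effective steps are independent and fair. Except with probability $e^{-m/C}$, at least $m/10$ of them are heads. The volume argument of Lemma \ref{graz} therefore gives
\[
\PP_2^*(X)\leq Ce^{-m/C}+C(1+\zeta/C)^{-m/10}\leq Ce^{-k^2/C}.
\]
Since $m\kappa^2\leq Ck$, Lemma \ref{push} ends the proof.
\end{proof}

\begin{lem}\label{pairs}
For each constant $C'$, the pairs of good trajectories with $\hat\Delta_1\leq L^{C'}\delta$ and $\hat\Delta_m\leq L^{C'}\delta$ have $\PP_2$-measure at most $L^Cr^{13d}$.
\end{lem}

\begin{proof}
The pairs with some $\hat\Delta_s<r^7$ have measure at most $L^Cr^{14d}$, by the invariance of $\mu$. By Lemma \ref{sep}, we may thus assume that there is a first $t\leq m$ with $\Delta_t>r/4$. The condition on $\hat\Delta_1$ alone gives a factor $L^C\delta^{2d}=L^Cr^{8d}$. We need a further factor $L^Cr^{5d}$.

By Lemma \ref{geo}(b), $\hat\Delta_s$ grows by a factor at most $L^C$ at each step. So there are at least $20$ indices $s\in[2,t-2]$ with $\Delta_s\geq r^{5/4}$. Fix $20$ of them; there are at most $m^{20}\leq L$ choices. The corresponding points $x_s$ are $r^{5/4}$-isolated in the union of the two trajectories.

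Suppose that $\Delta_{s+1}<r^{3/2}$ for all $20$ indices. Resample these $20$ points at scale $r^{5/4}$. By Lemma \ref{dens}(a), each condition has conditional probability at most $L^Cr^{d/4}$, which gives the required factor.

Otherwise, $\Delta_{s+1}\geq r^{3/2}$ for one of them. Then $x_s$ and $x_{s+1}$ are both $r^{3/2}$-isolated, and we resample them at this scale. The last chord of $x$ must lie in a set of measure $L^C\delta^{2d}$ determined by $y$. By Lemma \ref{dens}(b) and the invariance of $\mu$, this has conditional probability at most $L^Cr^{-3d}\delta^{2d}=L^Cr^{5d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{loops}]
Discard the trajectories having a piece as in Lemma \ref{graz} or Lemma \ref{short}. They have measure at most $nr^{d/3-o(1)}$. In a remaining trajectory, consider a loop $x_t,\dots,x_u$ with $u-t$ minimal.

This loop has a chord longer than $k\lambda$. Otherwise $u-t<N$, and \eqref{straight} would give $|x_t-x_u|\geq\lambda/2$. If it also has a chord shorter than $\lambda$, it contains $m+4$ consecutive long chords, by Lemma \ref{geo}(c). If not, the same is true, because a loop is not good and so cannot consist of at most $m+4$ long chords.

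Thus the loop contains a good piece $x_{s-1},\dots,x_{s+m+3}$. Fix $t$, $u$, $s$, and keep only the path from $t$ to $u$. By minimality, the four points $x_s$, $x_{s+1}$, $x_{s+m+1}$, $x_{s+m+2}$ are $\delta$-isolated in it. Resample them at scale $\delta$, and put
\[
z_0=T^2(x_{s-1}x_s),\qquad z=x_{s+1}x_{s+2},\qquad z_1=x_{s+m+2}x_{s+m+3}.
\]
Given $\omega$, the chord $z_0$ is distributed according to $\mu$ and determines $x_t$. By Lemma \ref{dens}(b), $z$ lies within $L^C\delta$ of $z_0$, and $z_1$ within $L^C\delta$ of $T^{m+1}z$. Each has conditional density at most $L^C\delta^{-2d}$.

Let $F(z_0,z_1)$ be the measure of the set of chords $z$ which satisfy these two distance conditions and start a good trajectory with $m$ chords. Let $Z(z_0)$ be the set of chords $z_1$ leading to a point $x_u\in B(x_t,\delta)$. By invariance, $\mu(Z(z_0))\leq C\delta^d$. Our event has measure at most
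\[
L^C\delta^{-4d}\,\EE\int\!\!\int_{Z(z_0)}F\,d\mu\,d\mu
\leq L^C\delta^{-4d}\delta^{d/2}\Bigl(\EE\iint F^2\,d\mu\,d\mu\Bigr)^{1/2}.
\]
Two chords counted in the same $F(z_0,z_1)$ start a pair as in Lemma \ref{pairs}, by Lemma \ref{geo}(b). Given such a pair, each of $z_0$ and $z_1$ ranges over a set of measure at most $L^C\delta^{2d}$. Hence $\EE\iint F^2\leq L^C\delta^{4d}r^{13d}$, and the bound above is at most
\[
L^C\delta^{-3d/2}r^{13d/2}=L^Cr^{d/2}.
\]

Summing over $t$, $u$, $s$, we get in total $nr^{d/3-o(1)}+n^3r^{d/2-o(1)}$. This is less than $r^{d/4}$, because $n\leq r^{-160}$ and $d>1920$.
\end{proof}

\section{Decay of correlations}\label{s:decay}

\begin{thm}\label{decay}
Let $d\geq3000$. For almost every $\omega$ there is $C_\omega$ such that the billiard in $K_\omega$ satisfies
\[
|\Cov_n(f,g)|\leq C_\omega\,n^{-d/2000}\,\|f\|\,\|g\|
\]
for all $n\geq1$ and all observables $f$, $g$. In particular, it is mixing.
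\end{thm}

\begin{thm}\label{clt}
Let $d\geq3000$. For almost every $\omega$ and every real observable $f$, the law under $\bar\mu$ of
\[
\frac1{\sqrt n}\sum_{s=0}^{n-1}\Bigl(f\circ T^s-\int f\,d\bar\mu\Bigr)
\]
tends to the centred normal law of variance $\Sigma_f^2=\Cov_0(f,f)+2\sum_{s\geq1}\Cov_s(f,f)\geq0$.
\end{thm}

Both proofs rest on a comparison with a Markov chain, and are given at the end of the section.

Write $\omega=(\omega',\theta)$, where $\theta$ consists of the parameters of scale $\delta$, and fix $\omega'$. Let $G'$ be $G$ without its terms of scale $\delta$. Let $\mathcal{R}$ be the set of lines on which $\min G'\leq-C_2\lambda^2$. On a chord of length $\ell$ we have $-\min G\asymp\ell^2$. So we can choose $C_2$ such that each line of $\mathcal{R}$ has a point lying at depth at least $\lambda$ in $K_\omega$ for every $\theta$. Conversely, every chord longer than $C\lambda$ belongs to $\mathcal{R}$.

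The states of the chain are the pairs $Y=(\theta,l)$, where $l$ is a line meeting the interior of $K_{(\omega',\theta)}$. In one step, $l$ is replaced by $Tl$; then, if $Tl\in\mathcal{R}$, the parameter $\theta$ is replaced by an independent copy. Both operations preserve the product of the law of $\theta$ and the measure on lines, restricted to the states. Start from this measure, and let $x_s$ be the exit point determined by $Y_s$. This defines a stationary measure $\QQ$ on paths, depending on $\omega'$, with normalization $\bar\QQ$. For a function $\Phi$ of the path, $\mu(\Phi)$ denotes its integral over the true trajectories of $K_\omega$.

\begin{lem}\label{comp}
Let $n\leq r^{-160}$, and let $\Phi$ be a Borel function of $x_0,\dots,x_n$, independent of $\omega$, with $|\Phi|\leq1$. Then
\[
\EE\,|\bar\mu(\Phi)-\bar\QQ(\Phi)|^2\leq Cr^{d/4}
\quad\text{and}\quad
|\EE\,\mu(\Phi)-\EE\,\QQ(\Phi)|\leq Cr^{d/4}.
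\]
\end{lem}

\begin{proof}
The renewals of $\theta$ cut a path into epochs, separated by long chords. If the path has no loop, different epochs visit disjoint sets of cells of scale $\delta$. Fix the epochs and these sets. Form $\theta^*$ by using, on each set, the copy of $\theta$ belonging to its epoch, and the first copy elsewhere. Then $\theta^*$ has the law of $\theta$. By locality, the chain produces a path with these data exactly when that path is a trajectory of $K_{(\omega',\theta^*)}$.

So $\QQ$ and $\PP(\,\cdot\mid\omega')$ agree on paths without loops. They have the same total mass, and Theorem \ref{loops} bounds the mean of their total variation distance by $Cr^{d/4}$. This gives the second inequality.

In the same way, $\QQ\otimes\QQ$ and $\PP_2(\,\cdot\mid\omega')$ agree on pairs of paths without loops which stay at distance at least $\delta$ from each other. The other pairs have $\PP_2$-measure at most $Cr^{d/4}+Cn^2\delta^d$. By Jensen's inequality, the total mass of $\QQ\otimes\QQ$ does not exceed that of $\PP_2(\,\cdot\mid\omega')$. Hence the mean total variation distance is again at most $Cr^{d/4}$.

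Expanding the square, we obtain $\EE|\mu(\Phi)-\QQ(\Phi)|^2\leq Cr^{d/4}$. The case $\Phi=1$ allows us to normalize.
\end{proof}

Let $P$ be the transition operator of the chain. In the next lemma, integrals and variances refer to its stationary probability.

\begin{lem}\label{mix}
Let $M=r^{-9}$, and let $\beta^2$ be the supremum of the variance of $P^Mf$ over all $f$ with $|f|\leq1$. Then $\EE\beta^2\leq Cr^{d/4}$.
\end{lem}

\begin{proof}
We prove a weak Poincar\'e inequality, in the sense of \cite{RW}. Put $f_t=P^tf$, and let $V_t$ be its variance. Let $h_t$ be obtained from $f_t$ by averaging over $\theta$ when $l\in\mathcal{R}$. This operation is an orthogonal projection, and $f_{t+1}(\theta,l)=h_t(\theta,Tl)$. Therefore
\[
e_t:=\int|f_t-h_t|^2=V_t-V_{t+1}.
\]
On $\mathcal{R}$, $h_t$ depends only on the line. We ignore irregular $\omega$ for the moment.

Describe a line $l$ by its exit point $x$ and its tangential component $p$ there. Let $\mathcal{B}$ be the ball of those $p$ for which $\sigma\geq\sqrt k\lambda$. Let $T'l$ be the outgoing line when $x$ is resampled at scale $\delta$. If $p\in\mathcal{B}$, the lines $l$, $Tl$ and $T'l$ belong to $\mathcal{R}$. Let $\varphi(x,p)$ be the mean of $|h_t(T'l)-h_{t+1}(l)|^2$ over the resampling. By Lemma \ref{cond}, the integral of $\varphi$ over $\{p\in\mathcal{B}\}$ is at most $e_{t+1}$. By Lemma \ref{dens}(c),
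\[
|h_{t+1}(x,p)-h_{t+1}(x,p')|^2\leq L^C\bigl(\varphi(x,p)+\varphi(x,p')\bigr)
\]
for $p,p'\in\mathcal{B}$ with $|p-p'|\leq L^{-C}\delta$.

Join two independent uniform points of $\mathcal{B}$ by $L^C/\delta$ equal steps. Each intermediate point has density at most $2^d$ times the uniform one. Summing the last inequality along the steps, we find that $h_{t+1}(l)$ differs from a function of $(\theta,x)$ by at most $L^C\delta^{-2}e_{t+1}$ in mean square on $\{p\in\mathcal{B}\}$. The same then holds for $h_t(Tl)$.

Let $\mathcal{V}$ be the set of states whose chord $xx'$ has length at least $k\lambda/2$. For such chords, $p\in\mathcal{B}$ at both ends. Thus, for $t\geq1$, $h_t$ is close on $\mathcal{V}$ both to a function of $(\theta,x)$ and to a function of $(\theta,x')$. Now $\mu\geq dA\,dA/C$, its marginals are multiples of $dA$, and any two boundary points are both at distance at least $k\lambda/2$ from half of the boundary. Hence these two functions are close to a common constant, for each $\theta$.

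The set $\mathcal{V}_0$ of lines meeting a small fixed ball around the origin lies in $\mathcal{V}$ for every $\theta$, and so does $T\mathcal{V}_0$. We can therefore take for this constant the mean $c_t$ of $h_t$ over $\mathcal{V}_0$, which does not depend on $\theta$. Comparing $h_{t+1}$ with $h_t\circ T$ on $\mathcal{V}_0$, we obtain
\begin{equation}\label{poinc}
\int_{\mathcal{V}}|h_t-c_t|^2+|c_{t+1}-c_t|^2\leq L^C\delta^{-2}(e_t+e_{t+1}+e_{t+2}).
\end{equation}

For $0\leq s\leq N$, the mean of $|f_{t+N}(Y_0)-f_{t+N-s}(Y_s)|^2$ equals $V_{t+N-s}-V_{t+N}$. Together with \eqref{poinc}, this controls $f_{t+N}(Y_0)-c_t$ on the event that one of $Y_0,\dots,Y_N$ is in $\mathcal{V}$. Since $N\leq L$,
\[
V_{t+N+3}\leq V_{t+N}\leq L^C\delta^{-2}(V_t-V_{t+N+3})+\varepsilon .
\]
Here $\varepsilon$ is four times the probability of the opposite event, plus the contribution of irregular $\omega$; it can be taken independent of $f$ and $t$. By Lemmas \ref{graz} and \ref{comp}, $\EE\varepsilon\leq Cr^{d/4}$.

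Thus $(V_t-\varepsilon)_+$ is divided by at least $1+L^{-C}\delta^2$ every $N+3$ steps. As $M\delta^2=r^{-1}$, the quantity $(V_M-\varepsilon)_+$ is negligible.
\end{proof}

Let $\Phi$ depend on the points up to time $s$, and $\Psi$ on those from time $s+M$ on, with $|\Phi|,|\Psi|\leq1$. By the Markov property,
\begin{equation}\label{fact}
|\bar\QQ(\Phi\Psi)-\bar\QQ(\Phi)\bar\QQ(\Psi)|\leq\beta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{decay}]
Increasing $i$ by one replaces $r$ by $r^8$. So, for each large $n$, we can choose $i$ with $r^{-20}\leq n<r^{-160}$. Then $M\leq n^{0.45}$ and $r^{d/4}\leq n^{-d/640}$. Apply Lemmas \ref{comp} and \ref{mix} and \eqref{fact} to $\Phi=f(x_0,x_1)$ and $\Psi=g(x_n,x_{n+1})$. For all Borel functions with $|f|,|g|\leq1$, we get
\[
\EE\,|\Cov_n(f,g)|^2\leq Cn^{-d/640}.
\]

Take a large cube in $\E^2$, and let $\phi_\alpha$, $\alpha\in\mathbb{Z}^{2d+2}$, be its Fourier exponentials. The weights $w_\alpha=(1+|\alpha|)^{-2d-3}$ are summable. After multiplication by a fixed cut-off function, an observable $f$ has Fourier coefficients at most $Cw_\alpha\|f\|$. Hence
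\[
|\Cov_n(f,g)|\leq CX_n\|f\|\,\|g\|,\qquad
X_n=\sum_{\alpha,\alpha'}w_\alpha w_{\alpha'}|\Cov_n(\phi_\alpha,\phi_{\alpha'})| .
\]
By Minkowski's inequality, $\EE X_n^2\leq Cn^{-d/640}$. Since $d/640-d/1000>1$, the series $\sum n^{d/1000}X_n^2$ converges almost surely, which gives the estimate. Mixing follows, because observables are dense in $L^2(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
By Theorem \ref{decay}, the correlations are almost surely summable. So a sum of $u$ distinct terms $f\circ T^s$ has variance at most $C'_\omega u\|f\|^2$. By approximation, it suffices to treat a countable set of observables, dense on a large ball, and hence a single $f$.

We use Bernstein's blocks. Split $[0,n)$ into $q$ blocks of length $\lfloor n^{0.48}\rfloor$, separated by gaps of length $\lceil n^{0.46}\rceil$, and a remainder shorter than one block and one gap. The terms outside the blocks have total variance $o(n)$ and may be dropped. Let $S_1,\dots,S_q$ be the sums of $f\circ T^s$ over the blocks. For a rational $t$, put $\Phi_u=\exp(\sqrt{-1}\,tS_u/\sqrt n)$.

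Choose $i$ as in the previous proof. By \eqref{fact} and stationarity, $\bar\QQ(\Phi_1\cdots\Phi_q)$ is within $q\beta$ of $\bar\QQ(\Phi_1)^q$. Lemmas \ref{comp} and \ref{mix} give
\[
\EE\,\bigl|\bar\mu(\Phi_1\cdots\Phi_q)-\bar\mu(\Phi_1)^q\bigr|^2\leq Cq^2n^{-d/640}.
\]
This is summable in $n$, so the difference tends to $0$ almost surely.

Subtracting $\int f\,d\bar\mu$ from $f$ multiplies both terms by the same number of modulus one. After this centring, $S_1/\sqrt n$ tends uniformly to $0$, and $\frac qn\int S_1^2\,d\bar\mu\to\Sigma_f^2$. Taylor's formula yields $\bar\mu(\Phi_1)^q\to\exp(-t^2\Sigma_f^2/2)$. The normalized sums have bounded variances, so their characteristic functions are equicontinuous. Convergence for rational $t$ therefore suffices.
\end{proof}

\begin{rem}
The numbers $3000$ and $2000$ have not been optimized, but some restriction on $d$ is inherent in the method. The chain is used for more than $\delta^{-2}$ steps, and among that many points a return within $\delta$ is to be expected unless $d>4$. We do not know whether a convex table of class $\mathcal{C}^2$ in the plane or in three-space can be mixing.
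\end{rem}

\begin{rem}
The second derivatives of $G$ have modulus of continuity $O(|\log\rho|^{-2})$ near the boundary. Our proof does not reach H\"older continuous curvature, because of the losses accumulated in Lemma \ref{short}.
\end{rem}

\section{Most convex bodies}\label{s:most}

In this section $d\geq1$ is arbitrary.

\begin{thm}\label{most}
Let $(\varepsilon_n)$ be a positive sequence tending to $0$. For most $K\in\bds$, there is no constant $A$ such that
\begin{equation}\label{rate}
|\Cov_n(f,g)|\leq A\varepsilon_n\|f\|\,\|g\|
\end{equation}
for all $n$ and all observables $f$, $g$.
\end{thm}

\begin{proof}
By Theorem \ref{KG}, we may work in the space of bodies with $\mathcal{C}^1$ boundary. Suppose that such bodies converge to a body $K$ of that space. For each line meeting the interior of $K$, the successive points of reflection and their normals converge. By dominated convergence, $\Cov_n(f,g)$ is continuous in $K$. So, for each integer $A$, the bodies satisfying \eqref{rate} form a closed set. They are mixing, and it remains to show that non-ergodic tables are dense.

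Let $xy$ be a double normal of $K$, for instance a longest chord. Let $S$ be an ellipsoid of revolution whose shortest axis is a slightly shorter segment inside $xy$, and whose other axes are very long. Since $K$ lies between the hyperplanes orthogonal to $xy$ at $x$ and $y$, the body $K\cap S$ is close to $K$. Let $K'$ be the union of all balls of a fixed small radius contained in $K\cap S$. It is convex, has a $\mathcal{C}^1$ boundary, is close to $K$, and coincides with $S$ near the two poles.

With the origin at its centre, write $\partial S=\{\ip{Qx}{x}=1\}$. Joachimsthal's integral $|\ip{Qx}{v}|$ is constant along the billiard trajectories of $S$. It attains its maximum only on the shortest axis. The chords on which it is nearly maximal thus form an arbitrarily small invariant neighbourhood of that double normal. This neighbourhood is also invariant for $K'$, so $K'$ is not ergodic.
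\end{proof}

\end{document}
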